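\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathbb O}
\newcommand{\one}{\mathbf 1}
\newcommand{\TT}{\mathcal T}
\newcommand{\JJ}{\mathcal J}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\m}{\mathfrak m}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\sVec}{\mathrm{sVec}}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
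\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}

\title[Skein algebras and Arthur parameters]
{Irreducible representations of skein algebras:\\ closed surfaces and Arthur parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simply connected simple complex Lie group, and let $\zeta$ be a root of unity of odd order subject to the usual mild restrictions. We classify the simple modules over the $G$--skein category of a closed surface $\Sigma$ at $\zeta$, above every point of the character variety. The classical shadow of Bonahon and Wong is refined to an \emph{Arthur parameter} $\psi\colon \pi_1(\Sigma)\times \SL_2(\C)\to G$. Every Arthur parameter occurs, and the simple modules with a given parameter are indexed by projective representations of its centralizer, or possibly of a subgroup of index $2$. For $G=\SL_n(\C)$ they are indexed by the ordinary irreducible representations of the centralizer. For each $\psi$, a finite part of this list gives the irreducible representations of the skein algebra. The generic representations and the Witten-Reshetikhin-Turaev representations are the two extreme cases, where $\SL_2(\C)$ is mapped trivially or principally.
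\end{abstract}

\maketitle

Bonahon and Wong proposed to classify the irreducible representations of the Kauffman bracket skein algebra of a surface, at a root of unity, in terms of flat $\SL_2(\C)$--connections. For closed surfaces, their work and its successors give the following statement.

\begin{thm}[\cite{BW1, BW3, FKL, GJS}]
\label{thm:Known}
Let $\Sigma$ be a closed oriented surface of genus at least $2$, and let the parameter of its Kauffman bracket skein algebra be a primitive $N$--root of $-1$ with $N$ odd. Each irreducible representation of this algebra has a \emph{classical shadow}, which is a character $\pi_1(\Sigma)\to\SL_2(\C)$. Every character is a classical shadow, and an irreducible character is the shadow of exactly one representation. \qed
\end{thm}

Theorem~\ref{thm:Known} does not describe what lies above the singular characters. This is where the Witten-Reshetikhin-Turaev representation is found \cite{BW5}, and the question is the subject of \cite{KK}. For groups of higher rank the singular characters are much more varied, and the results that we know of concern the generic part of the picture \cite{GJS, Kin, BFR}. In this article we give a classification over all characters and for all simple groups. The invariant that was missing is a homomorphism from $\SL_2(\C)$ that commutes with the classical shadow.

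Throughout, $\Sigma$ is a closed connected oriented surface of genus $g\geq1$, and $G$ is a simply connected simple complex Lie group with Lie algebra $\g$ and center $Z(G)$. We fix a primitive $N$--root of unity $\zeta$, where $N$ is odd, larger than the Coxeter number, and prime to $|Z(G)|$ and to the coefficients of the highest root. Fractional powers of $\zeta$ are taken to be $N$--roots of unity.

Let $\TT$ be the ribbon category of tilting modules for the quantum group of $G$ at $\zeta$. The \emph{skein category} $\Sk(\Sigma)$ has as objects the finite sets of framed points of $\Sigma$ colored by $\TT$. Its morphisms are the $\TT$--colored skeins in $\Sigma\times[0,1]$, and the \emph{skein algebra} is the endomorphism algebra of the empty object. For $G=\SL_2(\C)$ this is the Kauffman bracket skein algebra at $-\zeta^{1/2}$, after each knot is multiplied by $-1$. A \emph{module} is a contravariant linear functor $L$ from $\Sk(\Sigma)$ to vector spaces.

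An \emph{Arthur parameter} is a homomorphism
$$
\psi\colon \pi_1(\Sigma)\times\SL_2(\C)\to G
$$
that is algebraic on $\SL_2(\C)$ and whose image has reductive Zariski closure. Its centralizer in $G$ is a reductive group $S_\psi$. Our main result is the following.

\begin{thm}[Classification Theorem]
\label{thm:Main}
Every simple $\Sk(\Sigma)$--module takes finite-dimensional values and has an Arthur parameter, well defined up to conjugation.

Conversely, let $\psi$ be any Arthur parameter. There are a subgroup $S'_\psi\subset S_\psi$ of index at most $2$, containing $Z(G)$, and a central extension
$$
1\to\C^*\to\widetilde S_\psi\to S'_\psi\to1
$$
such that the simple modules with parameter $\psi$ are in bijection, up to isomorphism, with the irreducible algebraic representations of $\widetilde S_\psi$ in which $\C^*$ acts by its tautological character.
\end{thm}

In particular every Arthur parameter occurs. For the special linear group, the answer is completely explicit and does not depend on $\zeta$. Here an Arthur parameter is a direct sum
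$$
\psi=\bigoplus_i\,(r_i\boxtimes \C^{k_i})^{\oplus m_i}
$$
of determinant $1$, where $r_i$ is an irreducible representation of $\pi_1(\Sigma)$ of dimension $d_i$, where $\C^{k_i}$ is irreducible under $\SL_2(\C)$, and where the pairs $(r_i,k_i)$ are distinct.

\begin{thm}
\label{thm:SLn}
For $G=\SL_n(\C)$, the simple $\Sk(\Sigma)$--modules are in bijection with the pairs formed by a conjugacy class of Arthur parameters $\psi$ and an irreducible algebraic representation of
$$
S_\psi=\Bigl\{(g_i)\in\textstyle\prod_i\GL_{m_i}(\C);\ \prod_i(\det g_i)^{d_ik_i}=1\Bigr\}.
$$
\end{thm}

The restriction of $\psi$ to $\SL_2(\C)$ is determined by a nilpotent orbit of $\g$. It records which tilting modules act by zero. It is trivial exactly when no tilting module acts by zero, and this is forced when the centralizer of $\psi(\pi_1(\Sigma))$ is finite. It is principal exactly when all negligible morphisms act by zero, as they do in the Witten-Reshetikhin-Turaev theory. In higher rank there are intermediate families. For $\SL_3(\C)$, for instance, each homomorphism $\chi\colon\pi_1(\Sigma)\to\C^*$ gives a parameter $(\chi\boxtimes\C^2)\oplus\chi^{-2}$, whose simple modules are indexed by $\Z$.

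We now return to the skein algebra. For a representation $V$ of $G$, the class of its Frobenius pull-back is an integer combination of classes of tilting modules. Coloring a framed knot $K$ by this combination gives an element $K^V$ of the skein algebra. For $\SL_2(\C)$ and $V=\C^2$, this is the Chebyshev element used in \cite{BW1} to define the classical shadow.

\begin{thm}
\label{thm:Algebra}
The map $L\mapsto L(\emptyset)$ is a bijection from the simple $\Sk(\Sigma)$--modules with $L(\emptyset)\neq0$ to the irreducible representations of the skein algebra. In addition:
\begin{enumerate}
\item if $L$ has parameter $\psi$, the element $K^V$ acts on $L(\emptyset)$ by the scalar $\Tr_V\psi(K)$;
\item each Arthur parameter belongs to only finitely many irreducible representations of the skein algebra;
\item if the centralizer of $\psi(\pi_1(\Sigma))$ is $Z(G)$, there is at most one such representation;
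\item every nilpotent orbit of $\g$ arises from an irreducible representation of the skein algebra.
\end{enumerate}
\end{thm}

Two points are left open. Outside of type $A$ we do not compute the extension $\widetilde S_\psi$, and we do not know if $S'_\psi$ is ever different from $S_\psi$. Also, Lemma~\ref{lem:Empty} expresses $\dim L(\emptyset)$ as a multiplicity, but we have no closed formula deciding when it is non-zero. The shape of the answer recalls the Deligne-Langlands classification \cite{KL}, where only some representations of the centralizer appear. The term ``Arthur parameter'' is borrowed from the Langlands program; compare \cite{AG}.

The proof has three parts. A simple module first determines a prime tensor ideal of $\TT$, and these ideals correspond to nilpotent orbits by a theorem of Coulembier, Etingof and Ostrik \cite{CEO}. These authors also embed the corresponding quotients of $\TT$ in abelian tensor categories, assuming in general a conjecture on supports; see \cite{OU} for examples. In \S\ref{sect:Orbit} we construct the abelian category that we need without this conjecture, by adapting a counting argument of Etingof and Penneys \cite{EP}.

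We then locate the centralizer of the nilpotent orbit in this category. The idea of extracting a subgroup and a nilpotent element from a central functor comes from \cite{Bez3}, and the essential input is Bezrukavnikov's computation of the cohomology of tilting modules \cite{Bez1}.

Finally, in \S\S\ref{sect:Punctured}--\ref{sect:Filling}, we follow \cite{BW3} in removing a disk from $\Sigma$, and in passing to the part of a module where sweeping a strand across the puncture has no effect. We show that each local system carries an essentially unique simple object of this kind. For the zero orbit, this step is close to results of Ganev, Jordan and Safronov \cite{GJS} and of Kinnear \cite{Kin}, which are obtained by other methods.

\section{Tilting modules and skein categories}

\subsection{Tilting modules}
\label{subsect:Tilting}

We use the language of \cite{EGNO}. In particular a \emph{tensor category} is abelian and rigid, with objects of finite length and simple unit $\one$. An object $X$ of a braided category is \emph{transparent} if $c_{Y,X}c_{X,Y}=\Id$ for every $Y$.

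Let $U$ be Lusztig's quantum group of $G$ at $\zeta$. The following facts are standard \cite{AP, Jan}. The ribbon category $\Rep U$ of finite-dimensional modules of type $1$ is graded by the characters of $Z(G)$, and we call this grading the \emph{degree}. The Frobenius pull-back $V\mapsto V^\Fr$ is a braided tensor functor $\Rep G\to\Rep U$. It multiplies degrees by $N$, and its values are transparent with trivial twist. There is a finite list of $U$--modules $L_j$ such that every simple module is of the form $L_j\otimes V^\Fr$. The inclusion of $\TT$ induces a braided monoidal equivalence $K^b(\TT)\cong D^b(\Rep U)$.

A \emph{tensor ideal} of $\TT$ is an ideal of morphisms that is stable under tensor product with any object. A proper tensor ideal is \emph{prime} if, whenever it contains $f\otimes f'$, it contains $f$ or $f'$. Each indecomposable tilting module $T$ determines a two-sided cell of the affine Weyl group, and therefore a nilpotent orbit $\OO(T)\subset\g$ by Lusztig's bijection \cite{Lus}.

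\begin{thm}[\cite{Ost, Bez2, CEO}]
\label{thm:Primes}
Every nilpotent orbit is of the form $\OO(T)$. An indecomposable $T'$ is a summand of some $X\otimes T$ if and only if $\OO(T')\subset\overline{\OO(T)}$. For each orbit $\OO$, there is a largest tensor ideal $\p_\OO$ that does not contain $\Id_T$ when $\OO(T)=\OO$. The ideals $\p_\OO$ are exactly the prime tensor ideals of $\TT$. \qed
\end{thm}

The last assertion is the unconditional part of the classification of \cite{CEO}.

\subsection{The nilpotent orbit of a simple module}
\label{subsect:Type}

We will use a general fact on linear categories. Restriction to a full subcategory gives a bijection between the simple modules that do not vanish on this subcategory and the simple modules of the subcategory. Applied to the empty object, this proves the first sentence of Theorem~\ref{thm:Algebra}.

For a module $L$, let $\p_L$ consist of the morphisms $f$ of $\TT$ such that every skein with a coupon $f$ acts by zero on $L$. This is a tensor ideal.

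\begin{lem}
If $L$ is simple, the ideal $\p_L$ is prime.
\end{lem}

\begin{proof}
If $f\notin\p_L$, the images of the skeins with a coupon $f$ span a non-zero submodule, which is therefore $L$. If in addition $f'\notin \p_L$, it follows that some skein with a coupon $f$ and a coupon $f'$ acts non-trivially. Since $\Sigma\times[0,1]$ is connected, we can slide these coupons next to each other and merge them into a coupon $f\otimes f'$.
\end{proof}

We say that $L$ has \emph{type} $\OO$ if $\p_L=\p_\OO$. From now on we fix $\OO$. Set $\overline\TT=\TT/\p_\OO$, and let $\JJ\subset\overline\TT$ consist of the direct sums of indecomposables $T$ with $\OO(T)=\OO$. It is stable under duality and under tensor product with $\overline\TT$. Theorem~\ref{thm:Primes} has two consequences.
\begin{enumerate}
\item[(J1)] If $Q\in\JJ$ is non-zero, every object of $\JJ$ is a summand of $P\otimes Q$ for some $P\in\JJ$.
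\item[(J2)] If $r$ is a non-zero morphism of $\overline\TT$ and $Q\in\JJ$, then $\Id_Q=u\circ(\Id_X\otimes r)\circ v$ for some $X$, $u$, $v$.
\end{enumerate}

Let $\Sk^\JJ(\Sigma)$ be the full subcategory of the skein category of $\overline\TT$ whose objects have at least one color in $\JJ$. By maximality of $\p_\OO$, a simple module has type $\OO$ exactly when it is killed by $\p_\OO$ and does not vanish on $\Sk^\JJ(\Sigma)$. \emph{The simple modules of type $\OO$ are therefore in bijection with the simple $\Sk^\JJ(\Sigma)$--modules.}

\section{The tensor category of a nilpotent orbit}
\label{sect:Orbit}

\subsection{An abelian envelope}

A morphism $f$ is \emph{split} if $f=fhf$ for some $h$.

\begin{lem}
\label{lem:Split}
For every $f\colon X\to Y$ in $\overline\TT$ and every $Q\in\JJ$, the morphism $\Id_Q\otimes f$ is split.
\end{lem}

\begin{proof}
Consider the $n!$ morphisms $f^{\otimes n}\circ\beta$, where $\beta$ ranges over the positive permutation braids on $n$ strands. They belong to a space of dimension at most $(\dim X\dim Y)^n$, so they are linearly dependent for $n$ large. Take the smallest such $n$. We can assume $f\neq0$, so that $n\geq2$.

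Let $s_i$ be the generators of the braid group $B_n$, and set $\gamma_j=s_{n-1}s_{n-2}\cdots s_j$, with $\gamma_n=1$. Each permutation braid is uniquely of the form $\beta'\gamma_j$, for a permutation braid $\beta'\in B_{n-1}$. A non-trivial relation therefore reads
$$
\sum_j (r_j\otimes f)\circ\gamma_j=0,
$$
where $r_j$ is a combination of the $f^{\otimes(n-1)}\circ\beta'$. By minimality of $n$ some $r_j$ is non-zero. Let $k$ be the largest such index, and compose the relation with $\gamma_k^{-1}$.

For $j<i$ we have $\gamma_js_i=s_{i-1}\gamma_j$. Hence $\gamma_j\gamma_k^{-1}\in B_{n-1}s_{n-1}B_{n-1}$ for $j<k$. Also,
$$
(f\otimes f)\circ c_{X,X}=(\Id_Y\otimes f)\circ c_{X,Y}\circ(\Id_X\otimes f),
$$
and $B_{n-1}$ commutes with the action of $f$ on the last factor. It follows that
$$
r_k\otimes f=(\Id\otimes f)\circ h\circ(\Id\otimes f)
$$
for some $h\colon X^{\otimes(n-1)}\otimes Y\to Y^{\otimes(n-1)}\otimes X$. Write $\Id_Q=u(\Id\otimes r_k)v$ by (J2). Then $\Id_Q\otimes f=(\Id_Q\otimes f)h'(\Id_Q\otimes f)$ for $h'=(u\otimes\Id_X)(\Id\otimes h)(v\otimes\Id_Y)$.
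\end{proof}

The passage from splitting objects to tensor categories follows a known pattern \cite{BEO}. We give the argument since $\JJ$ may have infinitely many indecomposables.

\begin{prop}
\label{prop:Envelope}
There are a ribbon tensor category $\CC$ with enough projectives and a ribbon functor $F\colon\overline\TT\to\CC$ that identifies $\JJ$ with the projective objects of $\CC$. The ind-completion $\Ind\CC$ is the category of presheaves on $\JJ$.
\end{prop}

\begin{proof}
Give the linear presheaves on $\JJ$ the Day tensor product, and set $FX=\Hom(-,X)_{|\JJ}$. We have $(M\otimes FX)(P)=M(P\otimes X^*)$. Thus $F$ is monoidal, $F\one$ is the unit, and tensor product with $FX$ is exact. Fix a non-zero $Q\in\JJ$. By (J1), $M\otimes Q\neq0$ whenever $M\neq0$.

A finitely generated subobject $M$ of $P\in\JJ$ is the image of a morphism of $\JJ$, so $M\otimes Q$ is a summand of $P\otimes Q$ by Lemma~\ref{lem:Split}. A strictly increasing chain of such subobjects gives a strictly increasing chain of summands of $P\otimes Q$. Hence $P$ has finite length. Let $\CC$ be the category of presheaves of finite length. Its objects are the cokernels of morphisms of $\JJ$, and its projectives are the objects of $\JJ$. It contains each $FX$, since $FX\otimes Q^*\otimes Q\to FX$ becomes surjective after tensor product with $Q$.

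For $M\in\CC$, the object $M\otimes Q$ is projective by Lemma~\ref{lem:Split}. So the tensor product of $\CC$ is exact, as can be tested after tensor product with $Q$. When the tensor product is exact, a cokernel of a morphism between dualizable objects is dualizable. Thus $\CC$ is a multitensor category. If $\one=I\oplus I'$ with both summands non-zero, then $I\otimes Q$ and $I'\otimes Q$ are non-zero objects of $\JJ$ with zero tensor product, which contradicts the primeness of $\p_\OO$. So $\one$ is simple. The braiding and twist extend from $\JJ$ by right exactness.
\end{proof}

Recall that projective and injective objects coincide in a tensor category. The category $\CC$ inherits the grading by degree. It has a single tensor generator, since $\TT$ does.

\subsection{The group $H$}
\label{subsect:GroupH}

The functor $F$ extends to $D^b(\Rep U)=K^b(\TT)\to D^b(\CC)$. Let $\Phi^i(M)\in\CC$ be the $i$--th cohomology object of the image of $M$. For $V\in\Rep G$ we abbreviate $\Phi^i(V^\Fr)$ as $\Phi^i(V)$. These objects have trivial twist. They are transparent, because every object of $\CC$ is a quotient of some $FT$. Let $\ZZ_0$ be the category of subquotients of their direct sums. It is contained in the category $\ZZ$ of all transparent objects of $\CC$.

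To absorb the Koszul signs, we work in $\widetilde\CC=\CC\boxtimes\sVec$, where $\Pi$ denotes the odd line. By the K\"unneth formula,
$$
\Phi(V)=\bigoplus_i\Phi^i(V)\boxtimes\Pi^{\otimes i}
$$
defines a symmetric tensor functor from $\Rep G$ to the transparent objects of $\widetilde\CC$. Every subquotient of a $\Phi(V)$ is killed by an exterior power. By Deligne's theorem \cite[\S7]{Del1}, these subquotients therefore form a Tannakian category. We can identify it with $\Rep H$ for a closed subgroup $H\subset G$, well defined up to conjugation, in such a way that $\Phi$ is the restriction functor.

The grading by degree shows that $H$ contains $Z(G)$, since $N$ is prime to $|Z(G)|$. The parity in $\sVec$ defines a central element $z\in H$ with $z^2=1$. The simple objects of $\ZZ_0$ correspond to the irreducible representations of $H$, and \emph{a simple object $X$ can occur in $\Phi^i(V)$ only if $z$ acts on it by $(-1)^i$}.

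The group $H$ is reductive. Indeed, the largest quotient in $\Rep H$ of the projective cover of $\one$ is a non-zero projective representation $P$. Then $\one$ is a summand of $P\otimes P^*$, so it is projective as well. In particular $\ZZ_0$ is semisimple.

Let $E=\C[H]$, considered as a commutative algebra in $\Ind\Rep H\subset\Ind\widetilde\CC$ through left translation. Let $\DD$ be the braided category of finitely generated $E$--modules in $\Ind\widetilde\CC$, and write $X_E=X\otimes E$. The functor $X\mapsto X_E$ is exact and faithful. It sends the objects of $\ZZ_0$ to sums of copies of $\one$ and $\Pi$.

The group $H$ acts on $E$ by right translation. For a reductive subgroup $S\subset H$, descent along $H\to H/S$ gives an equivalence
\begin{equation}
\label{eq:Descent}
\{E^S\text{--modules in }\Ind\widetilde\CC\}\cong\{S\text{--equivariant objects of }\Ind\DD\}.
\end{equation}
It sends $M$ to $M\otimes_{E^S}E$, and its inverse takes $S$--invariants.

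\begin{lem}
\label{lem:Finite}
There is a projective $P_0\in\CC$ such that every projective of $\CC$ is a summand of some $P_0\otimes Y$ with $Y\in\ZZ_0$. The category $\DD$ is a finite braided tensor category. If $X\in\widetilde\CC$ is simple, then $X_E$ is semisimple, and every simple object of $\DD$ is a summand of such an $X_E$.
\end{lem}

\begin{proof}
A simple $X\in\CC$ is a composition factor of some $FT$. A composition series of $T$ shows that $X$ is a subquotient of some $\Phi^i(L_j)\otimes Y$, with $Y\in\ZZ_0$ and $L_j$ as in \S\ref{subsect:Tilting}. Let $P$ be the projective cover of $\one$, and set $P_0=\bigoplus_{i,j}\Phi^i(L_j)\otimes P$. Then $X\otimes P$ is a subquotient of $P_0\otimes Y$, and therefore a summand. It surjects to $X$, which proves the first assertion.

It follows that $P_1=(P_0\oplus P_0\otimes\Pi)_E$ is a projective generator of $\DD$. Its endomorphism algebra is finite-dimensional, because $E$ is semisimple with finite multiplicities. So $\DD$ is a finite abelian category.

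For $X$ simple, the socle of $X_E$ is $H$--invariant, so it is all of $X_E$ by \eqref{eq:Descent}. A simple $E$--module contains a simple object $X$ of $\widetilde\CC$, so it is a quotient of $X_E$. The simple objects of $\DD$ are thus summands of dualizable objects, and in particular are flat. Extensions of flat objects are flat, so the tensor product of $\DD$ is exact. Rigidity follows as in Proposition~\ref{prop:Envelope}. The unit is simple, because $E$ has no non-trivial ideal that is invariant under left translation.
\end{proof}

For a simple $X\in\CC$, let $T_X$ be the indecomposable tilting module such that $FT_X$ is the injective hull of $X$. We note that
\begin{equation}
\label{eq:Hull}
FT_\one\otimes Y\cong FT_Y\qquad\text{for every simple }Y\in\ZZ_0.
\end{equation}
Indeed, the multiplicity of a simple $X$ in the socle of the left-hand side is the multiplicity $[X\otimes Y^*:\one]$. If it is non-zero, the semisimple object $X_E$ contains $\one$ or $\Pi$. Then $X$ embeds in $E$ or $E\otimes\Pi$, so that $X\in\ZZ_0$. In that case the multiplicity is $\dim\Hom(X,Y)$.

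\subsection{Identifying $H$}

\begin{thm}
\label{thm:Centralizer}
The group $H$ is a Levi factor of the centralizer $Z_G(e)$ of an element $e\in\OO$. Every simple transparent object of $\CC$ belongs to $\ZZ_0$.
\end{thm}

The proof uses the cohomology of the small quantum group $u\subset U$. For $M\in D^b(\Rep U)$ of degree zero, set $\HH(M)=H^\bullet(u,M)$. By \cite{GK}, $\HH(\one)$ is the ring of functions on the nilpotent cone $\NN$, with $\g^*$ in cohomological degree $2$. Thus $\HH(M)$ is a graded $G$--equivariant coherent sheaf on $\NN$. For representations $V$ of $G/Z(G)$, we have
$$
\Hom_G(V,\HH(M))=\Ext^\bullet_U(V^\Fr,M),\qquad \HH(M\otimes V^\Fr)=\HH(M)\otimes V.
$$

Let $W_{\mathrm f}$ be the finite Weyl group. Call a tilting module \emph{spherical} if it is the indecomposable module $T(w\cdot0)$ of highest weight $w\cdot 0$, for an element $w$ of the affine Weyl group that has minimal length in $W_{\mathrm f}wW_{\mathrm f}$.

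\begin{thm}[Bezrukavnikov {\cite[Theorem~1 and \S3.2]{Bez1}}]
\label{thm:Bez}
Let $T$ be an indecomposable tilting module of degree zero. If $T$ is not spherical, then $\HH(T)=0$. If $T$ is spherical, the support of $\HH(T)$ is $\overline{\OO(T)}$. Away from the boundary of this orbit, $\HH(T)$ is an irreducible equivariant vector bundle on $\OO(T)$. The orbit and the bundle together determine $T$. \qed
\end{thm}

\begin{lem}
\label{lem:Spherical}
If $X\in\CC$ is simple, transparent and of degree zero, then $T_X$ is spherical.
\end{lem}

\begin{proof}
Encircling a strand by a loop colored by $Y\in\TT$ defines a natural endomorphism of the objects of $\TT$ and of $\CC$. Its only eigenvalue on $T(\lambda)$ is the value of the character of $Y$ at $\zeta^{2(\lambda+\rho)}$. By our hypotheses on $N$, these eigenvalues and the degree determine the linkage class of $\lambda$. Since $X$ is transparent, the encircling operators act on $X\otimes X'$ as they do on $X'$. Taking $X'=\one$ shows that $T_X=T(w\cdot0)$, with $w$ minimal in $W_{\mathrm f}w$.

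Suppose that $ws<w$ for a simple reflection $s\in W_{\mathrm f}$. Then $T_X$ is a summand of the translation of $T(ws\cdot0)$ through the $s$--wall \cite[II.7 and II.E]{Jan}. Let $\omega_s$ be the fundamental weight of $s$, and set $Y=T(\omega_s)$. We conclude that $T_X$ is a summand of $T'\otimes Y$, for a tilting module $T'$ in the linkage class of $-\omega_s$. Hence $\Hom(X\otimes FY^*,FT')\neq0$, and $Y^*$ has a non-zero summand in this linkage class. But the component of $Y^*$ in this class is the translation of the trivial module to the $s$--wall. This translation is zero, because $-\omega_s$ is not dominant.
\end{proof}

\begin{proof}[Proof of Theorem~{\upshape\ref{thm:Centralizer}}]
In this proof $V$ is a representation of $G/Z(G)$. Let $\HH^\circ(M)$ be the restriction of $\HH(M)$ to the complement of $\overline\OO-\OO$ in $\NN$. We work in the abelian category of graded equivariant coherent sheaves on this complement that are supported on $\OO$. Its objects have finite length, and the grading shift $\langle1\rangle$ acts freely on its simple objects. For $X$ as in Lemma~\ref{lem:Spherical}, Theorem~\ref{thm:Bez} gives a simple object $\mathcal S_X=\HH^\circ(T_X)$. The objects $\mathcal S_X\langle n\rangle$ are pairwise non-isomorphic.

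\smallskip\noindent\textsc{Step 1: a count of multiplicities.}
Let $C^\bullet$ be the minimal complex of tilting modules that represents $T_\one\otimes V^\Fr$. The orbits of its indecomposable terms are contained in $\overline\OO$. Thus $FC^\bullet$ is a bounded complex of projectives, with differentials in the radical. Its cohomology objects $FT_\one\otimes\Phi^i(V)$ are projective, so its differentials are zero. By \eqref{eq:Hull},
$$
C^i=\bigoplus_XT_X^{\oplus[\Phi^i(V):X]}\ \oplus\ (\text{terms with orbit in }\overline\OO-\OO),
$$
where $X$ ranges over the simple objects of $\ZZ_0$. The last terms are killed by $\HH^\circ$.

Filter $C^\bullet$ by the subcomplexes $C^{\geq i}$. The connecting homomorphism
$$
\HH^\circ(C^i[-i])\to\HH^\circ(C^{\geq i+1})\langle1\rangle
$$
goes from a sum of objects $\mathcal S_X\langle-i\rangle$ to an object with composition factors among the $\mathcal S_{X'}\langle1-j\rangle$, where $X'$ occurs in $\Phi^j(V)$. It can be non-zero only if some $X$ occurs in both $\Phi^i(V)$ and $\Phi^{i+1}(V)$, which is excluded by parity. Therefore
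\begin{equation}
\label{eq:Count}
[\mathcal S_\one\otimes V]=\sum_{i,X}\,[\Phi^i(V):X]\ [\mathcal S_X\langle-i\rangle]
\end{equation}
in the Grothendieck group.

\smallskip\noindent\textsc{Step 2: the nilpotent element.}
A $G$--submodule $V\subset\C[\NN]$ of polynomials of degree $k$ defines a morphism $\kappa_V\colon V^\Fr\to\one[2k]$. Applying $\Phi$ to $\kappa_{\g^*}$ gives an $H$--invariant linear form on $\g^*$, namely an element $e\in\g$ centralized by $H$. The product of $\C[\NN]$ is the cup product, so $\Phi(\kappa_V)$ is the evaluation at $e$. In particular the invariant polynomials of positive degree vanish at $e$, and $e\in\NN$.

Let $\eta\colon\one\to T_\one$ be a morphism such that $F\eta$ is injective. For instance, take a suitable component of the coevaluation of $T_\one$. It is an invariant section of $\HH(T_\one)$. If $V$ annihilates this section, then $\eta\kappa_V=0$. It follows that $\Phi(\kappa_V)=0$, and that $V$ vanishes at $e$. So $e$ belongs to the support of $\eta$, which is contained in $\overline\OO$.

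Conversely, suppose that $V$ vanishes at $e$. Let $C^\bullet$ be the complex of Step~1 for $V^*$. The transpose of $\kappa_V$ gives a morphism $T_\one\to T_\one\otimes(V^*)^\Fr[2k]$, represented by a map $a\colon T_\one\to C^{2k}$. We have $Fa=0$, so no component of $a$ is an isomorphism. The components $T_\one\to T_\one$ are nilpotent, and therefore vanish on the simple object $\mathcal S_\one$. The other components also vanish on $\mathcal S_\one$, since $\mathcal S_X\not\cong\mathcal S_\one$ for $X\neq\one$.

The image of $\mathcal S_\one$ in $\HH^\circ(C^\bullet)\langle2k\rangle$ is consequently contained in that of $\HH^\circ(C^{\geq 2k+1})\langle2k\rangle$. The composition factors of this object are of the form $\mathcal S_X\langle n\rangle$ with $n<0$, so the image of $\mathcal S_\one$ is zero. But the map $\mathcal S_\one\to\mathcal S_\one\otimes V^*\langle 2k\rangle$ is the multiplication by the functions of $V$. Hence $V$ vanishes on $\OO$.

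This proves that $\OO$ is contained in the closure of the orbit of $e$, and therefore that $e\in\OO$. In addition, $\eta$ is a non-zero invariant section of $\mathcal S_\one$. So $\mathcal S_\one$ is the trivial line bundle.

\smallskip\noindent\textsc{Step 3: conclusion.}
Since $H$ is reductive, it is contained in a Levi factor $H_1$ of $Z_G(e)$. Forget the grading in \eqref{eq:Count} and compare the multiplicities of the trivial bundle. This gives $\dim V^{H_1}=\dim V^H$ for every $V$. Thus $G/H_1$ and $G/H$ have the same regular functions, and $H=H_1$.

Every irreducible representation of $H_1/Z(G)$ occurs in some $V$. By \eqref{eq:Count}, every irreducible bundle on $\OO$ on which $Z(G)$ acts trivially is therefore some $\mathcal S_X$ with $X\in\ZZ_0$. If $X'$ is simple, transparent and of degree zero, we deduce that $\mathcal S_{X'}$ is a shift of such an $\mathcal S_X$, and that $X'=X$. For $X'$ of arbitrary degree, choose a non-zero $Y\in\ZZ_0$ of opposite degree. A simple subobject $X$ of $X'\otimes Y$ belongs to $\ZZ_0$, and $X'$ is a quotient of $X\otimes Y^*$.
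\end{proof}

As a consequence, \emph{the only simple transparent objects of $\DD$ are $\one$ and $\Pi$}. Indeed, such an object is a summand of $X_E$ with $X$ simple. The largest transparent subobject of $X_E$ is $H$--invariant, so $X$ is transparent and Theorem~\ref{thm:Centralizer} applies.

\section{The punctured surface}
\label{sect:Punctured}

\subsection{Half-braidings}

For an object $X$ of $\CC$ or $\DD$, let $X^+$ and $X^-$ be the objects of the Drinfeld center defined by the half-braidings $c_{X,Y}$ and $c_{Y,X}^{-1}\colon X\otimes Y\to Y\otimes X$.

For an ind-object $W$ with a half-braiding $\sigma$, let $W^0$ be the largest subobject on which $\sigma_Y=c_{W,Y}$ for all $Y$. It suffices to test this condition on a tensor generator $Y$, so $W^0$ is the kernel of a single morphism $W\to W\otimes Y\otimes Y^*$. Therefore $(X^+\otimes W\otimes X'^+)^0=X\otimes W^0\otimes X'$, and the construction commutes with $X\mapsto X_E$. A half-braiding on an $E$--module, defined against $\widetilde\CC$ and $E$--linear, descends to a half-braiding against $\DD$ as soon as it agrees with $c$ on $E$.

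\begin{lem}
\label{lem:Center}
Let $(W,\sigma)$ be an object of the Drinfeld center of $\DD$, such that $\sigma_Y=c_{W,Y}$ for every transparent $Y$. Then $W$ is a quotient of a direct sum of objects $X^+\otimes Y_E^-$, with $X\in\DD$ and $Y\in\CC$.
\end{lem}

\begin{proof}
Let $\mathcal K$ be the tensor subcategory of the center generated by all $X^+$ and $X^-$. Its centralizer consists of the $X^+$ with $X$ transparent. The hypothesis thus says that $W$ is in the double centralizer of $\mathcal K$. The center of a finite tensor category is non-degenerate, so this double centralizer is $\mathcal K$ by Shimizu's theorem \cite[\S4]{Shi}.

The tensor functor $\DD\boxtimes\DD\to\mathcal K$ defined by $X^+\otimes X'^-$ is surjective. It therefore sends projectives to projectives \cite[Theorem~6.1.16]{EGNO}. Let $P$ be the image of the projective cover of $\one$. The projective $W\otimes P$ is a subquotient of the image of a projective, so it is a summand of this image. It surjects to $W$. Finally, projectives of $\DD$ are summands of free modules, and $\Pi^+=\Pi^-$.
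\end{proof}

\subsection{The internal skein algebra}
\label{subsect:Internal}

Let $\Sigma^\circ$ be the complement of an open disk in $\Sigma$, and mark a small disk in $\partial\Sigma^\circ\times[0,1]$. Any edge of a skein can be made projective by fusing it with a projective strand pulled alongside. Up to equivalence, $\Sk^\JJ$ is thus the admissible skein category of $\CC$ in the sense of \cite{BH}, and we can use all objects of $\CC$ as colors.

The \emph{internal skein algebra} $A\in\Ind\CC$ is defined as follows. For $P$ projective, $\Hom(P,A)$ is the space of skeins in $\Sigma^\circ\times[0,1]$ with one endpoint, located in the marked disk and colored by $P$. The product is the superposition. Let
$$
\LL=\int^{X\in\CC}X^*\otimes X
$$
be the coend, with structure maps $i_X\colon X^*\otimes X\to\LL$. Brown and Ha\"ioun \cite{BH} identify admissible skein categories with factorization homology, which was computed by Ben-Zvi, Brochier and Jordan \cite{BBJ1, BBJ2}. The outcome is the following.

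\begin{prop}[\cite{BH, BBJ1, BBJ2}]
\label{prop:Model}
\ 
\begin{enumerate}
\item The $\Sk^\JJ(\Sigma^\circ)$--modules $L$ correspond to the left $A$--modules $M$ in $\Ind\CC$, with $L(P)=\Hom(P,M)$.
\item A presentation of $\Sigma^\circ\times[0,1]$ as a ball with $2g$ handles gives an isomorphism $A\cong\LL^{\otimes2g}$, where $i_X$ corresponds to an $X$--colored strand running through a handle. For the handles given by standard generators of $\pi_1(\Sigma^\circ)$, the factors are subalgebras and this isomorphism is their product.
\item Carrying a point colored by $Y$ around the puncture defines a natural automorphism $\tau_Y$ of the module $M\otimes Y$. For one of the two directions of travel, $\sigma_Y=c_{M,Y}\tau_Y$ is a half-braiding on $M$. Module maps respect these half-braidings, and the half-braiding of the module $M\otimes X$ is that of $(M,\sigma)\otimes X^-$.
\item The $\Sk^\JJ(\Sigma)$--modules correspond to the $A$--modules for which $\tau_Y=\Id$ for every $Y$. \qed
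\end{enumerate}
\end{prop}

The condition in (4) says that a strand can be swept across the puncture. We call such modules \emph{closed}. For any module $M$, the subobject $M^0$ is the kernel of a module map, so it is a closed submodule. It plays the part of the off-diagonal kernel of \cite{BW3}.

Let $\LL_0\subset\LL_\ZZ\subset\LL$ be the coends of $\ZZ_0$ and $\ZZ$. The skeins colored by $\ZZ_0$ and by $\ZZ$ span central subalgebras $B_0\subset B$ of $A$. In any handle presentation, $B_0=\LL_0^{\otimes2g}$ and $B=\LL_\ZZ^{\otimes2g}$. The twist is trivial on $\ZZ_0$, so Tannakian reconstruction identifies $B_0$ with the ring of functions on
$$
H^{2g}=\Hom(\pi_1(\Sigma^\circ),H),
$$
on which $H$ acts by conjugation. An arc colored by $Y\in\ZZ_0$ gives the matrix coefficients, in $Y$, of the holonomy along this arc. In $\Ind\DD$, the algebra $(B_0)_E$ becomes the constant algebra $\C[H^{2g}]\otimes\one$.

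The coend $\LL$ is spanned by the images of $i_P$ with $P$ projective. By Lemma~\ref{lem:Finite}, it is thus generated over $\LL_0$ by the image of $i_{P_0}$. For the projective generator $P_1$ of $\DD$, it follows that
\begin{equation}
\label{eq:FiniteModule}
\Hom(P_1,A_E)\text{ is a finitely generated }\C[H^{2g}]\text{--module}.
\end{equation}
This module is faithful, since $B_0$ is a subalgebra of $A$.

\subsection{Ideals}

\begin{prop}
\label{prop:Ideals}
Every two-sided ideal $\mathfrak I$ of the algebra $A_E\in\Ind\DD$ is generated by $\mathfrak I\cap B_E$.
\end{prop}

\begin{proof}
\textsc{Step 1: boundary tangles.}
Consider a tangle in a collar of the boundary of the handlebody $\Sigma^\circ\times[0,1]$, with endpoints in the marked disk. Adding it to skeins defines an operator $X\otimes A\to A$, where $X$ is the product of the colors of its endpoints.

The circle $\partial\Sigma^\circ\times\{\frac12\}$ is connected. We can therefore drag the points where the tangle crosses this circle until they are next to the marked disk. Cutting at these points splits the tangle into an upper part and a lower part. The operator is consequently a composition of braidings and coevaluations, followed by a two-sided multiplication $A\otimes A\otimes A\to A$. This is an identity between morphisms of $\Ind\CC$, so it persists in $\Ind\DD$. Hence all two-sided ideals of $A_E$ are stable under boundary tangles.

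\smallskip\noindent\textsc{Step 2: meridians and longitudes.}
Put the handlebody in standard position, so that $A=\LL^{\otimes2g}$. Give $\LL$ the half-braiding $\sigma$ for which each $i_X\colon(X^*)^+\otimes X^-\to\LL$ is a morphism of the center. The operator $\sigma_Y$ adds a strand passing between the two feet of the handle. Adding a strand that runs through the handle gives an isomorphism
$$
h_Y\colon\LL\otimes Y^-\to Y^+\otimes\LL,
$$
defined by $h_Y\circ(i_X\otimes\Id_Y)=(\Id_Y\otimes i_{X\otimes Y})\circ(\mathrm{coev}_Y\otimes\Id)$. This formula shows that $h_Y$ is a morphism of the center. Its inverse adds a strand running in the opposite direction. The operators $\sigma_Y$ and $h_Y^{\pm1}$ are all given by boundary tangles.

We claim that $\LL^0=\LL_\ZZ$. Write $\CC$ as the category of comodules over a coalgebra $R$, so that $\ZZ$ corresponds to a subcoalgebra $R_\ZZ$. Then $\LL$ is the image of the bicomodule $R$ under the exact faithful functor $\otimes\colon\Ind(\CC\boxtimes\CC)\to\Ind\CC$. The half-braidings $\sigma$ and $c$ differ by the double braiding with the second factor. So $\LL^0$ is the image of the largest sub-bicomodule whose second coaction takes values in $R_\ZZ$. This sub-bicomodule is $R_\ZZ$, which proves the claim.

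\smallskip\noindent\textsc{Step 3: one handle at a time.}
For $0\leq k\leq2g$, set
$$
\mathfrak I_k=\mathfrak I\cap\bigl(\LL_\ZZ^{\otimes k}\otimes\LL^{\otimes(2g-k)}\bigr)_E.
$$
It suffices to show that a two-sided ideal containing $\mathfrak I_k$ also contains $\mathfrak I_{k-1}$.

Give $A_E$ the half-braiding that is $\sigma$ on the $k$--th factor and $c$ on the others. Extend the operators $h_Y$ of the $k$--th factor to $A_E$, by braiding in the center past the other factors. By Step~1, $W=\mathfrak I_{k-1}$ is a subobject in the center and is stable under the $h_Y^{\pm1}$. By Step~2, $W^0=\mathfrak I_k$.

The ind-object $W$ is a union of objects satisfying the hypothesis of Lemma~\ref{lem:Center}. It is therefore spanned by the images of morphisms $f\colon X^+\otimes Y_E^-\to W$ of the center. Transpose $f$ to $f'\colon X^+\to W\otimes(Y_E^*)^-$. Then $h_{Y^*}f'$ is a morphism of the center from $X^+$ to $(Y_E^*)^+\otimes W$, so its image is contained in $Y_E^*\otimes W^0$. Thus $f'$ takes values in $h_{Y^*}^{-1}(Y_E^*\otimes\mathfrak I_k)$. By Step~1, the image of $f$ is contained in every two-sided ideal that contains $\mathfrak I_k$.
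\end{proof}

\section{Filling the puncture}
\label{sect:Filling}

For $x\in H^{2g}$, let $A_x$ and $B_x$ be the quotients of $A_E$ and $B_E$ by the maximal ideal of $x$ in $\C[H^{2g}]$. By \eqref{eq:FiniteModule} and Nakayama's Lemma, they are non-zero algebras of finite length in $\DD$. An $A_x$--module is in particular an $A$--module in $\Ind\widetilde\CC$, so Proposition~\ref{prop:Model} applies to it.

\begin{lem}
\label{lem:Local}
Every proper two-sided ideal of $A_x$ is nilpotent. If $x$ belongs to $\Hom(\pi_1(\Sigma),H)$, then $\tau_Y=\Id$ on every simple $A_x$--module for every transparent $Y$.
\end{lem}

\begin{proof}
The transparent objects of $\DD$ form a finite symmetric tensor category, which has a fiber functor to $\sVec$ \cite{Del2}. Composing it with $Y\mapsto Y_E$ gives a fiber functor $\omega\colon\ZZ\to\sVec$. The image of $B_x$ in $\sVec$ is a non-zero finite-dimensional supercommutative algebra. Its $\C$--points are the $2g$--tuples of tensor automorphisms of $\omega$ that restrict to $x$ on $\ZZ_0$.

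Let $\Gamma$ be the group of tensor automorphisms of $\omega$ that are trivial on $\ZZ_0$. It is finite, by the case $x=1$. By Theorem~\ref{thm:Centralizer} it acts trivially on all simple objects, and therefore unipotently on all objects. So $\Gamma$ is trivial. It follows that $B_x$ has exactly one $\C$--point, and that its proper ideals are nilpotent. Since $B$ is central, the first assertion now follows from Proposition~\ref{prop:Ideals}.

For $Y\in\ZZ$, the matrix coefficients of $\tau_Y-\Id$ belong to $B$. They vanish at the $\C$--points that satisfy the relation of the surface group. If $x$ satisfies this relation, the product of commutators associated to the unique point of $B_x$ lies in $\Gamma$, so it is trivial. These matrix coefficients therefore generate a proper ideal of $B_x$, hence a nilpotent ideal of $A_x$. Such an ideal kills every simple module.
\end{proof}

\begin{prop}
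\label{prop:Fiber}
For every $x\in\Hom(\pi_1(\Sigma),H)$, there exists a closed simple $A_x$--module $\Omega$. Every closed simple $A_x$--module is isomorphic to $\Omega$ or to $\Omega\otimes\Pi$.
\end{prop}

\begin{proof}
Let $M$ be any simple $A_x$--module. By Lemma~\ref{lem:Local}, $(M,\sigma)$ is an object of the center of $\DD$ that satisfies the hypothesis of Lemma~\ref{lem:Center}. So there is a non-zero morphism $X^+\otimes Y_E^-\to M$ in the center, and its transpose is a non-zero morphism $X^+\to M\otimes(Y_E^*)^-$. By Proposition~\ref{prop:Model}(3), this shows that the closed module $(M\otimes Y_E^*)^0$ is non-zero. Let $\Omega$ be one of its simple submodules.

Let $\Omega'$ be another closed simple module. By Lemma~\ref{lem:Local}, both are modules over the unique simple quotient of $A_x$. A simple algebra in a finite tensor category is exact, by the theorem of Coulembier, Stroi\'nski and Zorman \cite{CSZ}. Its modules thus form an indecomposable exact module category. By \cite[\S7.6]{EGNO}, there is a non-zero module map $f\colon\Omega\otimes X\to\Omega'$ for some $X\in\DD$.

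Since $\Omega$ and $\Omega'$ are closed, $f$ is a morphism $\Omega^+\otimes X^-\to\Omega'^+$ of the center. Let $X_0$ be the image of its transpose $X^-\to(\Omega^*\otimes\Omega')^+$. Then $X_0^+=X_0^-$, so $X_0$ is transparent. The map $f$ factors through $\Omega\otimes X_0$, and the composition factors of $X_0$ are isomorphic to $\one$ or $\Pi$. There is consequently a non-zero module map to $\Omega'$ from $\Omega$ or from $\Omega\otimes\Pi$.
\end{proof}

\section{The classification}

\subsection{The Arthur parameter of a simple module}
\label{subsect:Parameter}

By \S\ref{subsect:Type} and Proposition~\ref{prop:Model}, the simple modules $L$ of type $\OO$ correspond to the closed simple $A$--modules $M$ in $\Ind\CC$.

\begin{lem}
\label{lem:Support}
A closed simple $A$--module $M$ is killed by the ideal $\m\subset B_0$ of a unique closed $H$--orbit in $\Hom(\pi_1(\Sigma),H)$.
\end{lem}

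\begin{proof}
The module $M$ is a quotient of some $A\otimes P$. By \eqref{eq:FiniteModule}, $\Hom(P_1,M_E)$ is thus a non-zero finitely generated $\C[H^{2g}]$--module. Its support is $H$--invariant, and is contained in $\Hom(\pi_1(\Sigma),H)$ because $M$ is closed. This support contains a closed orbit, with ideal $\m$. Nakayama's Lemma gives $\m M\neq M$, so that $\m M=0$. The orbit is unique, since distinct closed orbits have comaximal ideals.
\end{proof}

By Theorem~\ref{thm:Centralizer} and the theorems of Jacobson-Morozov and Kostant \cite[Chapter~3]{CM}, $H$ is the centralizer of a homomorphism $\phi\colon\SL_2(\C)\to G$ whose differential sends $\bigl(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\bigr)$ to $e$. Two such homomorphisms are conjugate by a unique element of the unipotent radical of $Z_G(e)$, and by uniqueness this element commutes with $H$.

The orbit of $x\in\Hom(\pi_1(\Sigma),H)$ is closed exactly when the image of $x$ has reductive Zariski closure \cite{Ric}. Therefore $x\mapsto\psi=(x,\phi)$ gives a bijection between the closed $H$--orbits and the conjugacy classes of Arthur parameters with nilpotent orbit $\OO$. The stabilizer of $x$ is $S=S_\psi$. We define the \emph{Arthur parameter} of $L$ to be the one that corresponds to the orbit of Lemma~\ref{lem:Support}.

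\subsection{Proof of the Classification Theorem~\ref{thm:Main}}
\label{subsect:ProofMain}

Fix a closed orbit $H\cdot x$, with ideal $\m$ and stabilizer $S$, so that $B_0/\m=E^S$. For an $A$--module $M$ killed by $\m$, define its \emph{fiber} to be $M_x=M\otimes_{E^S}E$. By \eqref{eq:Descent}, this identifies the closed $A$--modules in $\Ind\widetilde\CC$ that are killed by $\m$ with the $S$--equivariant closed $A_x$--modules.

Let $\MM$ be the category of closed $A$--modules in $\Ind\CC$ that are killed by $\m$ and whose fiber is semisimple of finite length. It is stable under subquotients. It contains every closed simple module $M$ killed by $\m$. Indeed $M_x$ is a quotient of some $A_x\otimes P_E$, and its socle is $S$--invariant. The simple objects of $\MM$ are thus exactly the simple modules with parameter $\psi$.

The category $\MM$ is non-zero. To see this, consider the module $\Omega$ of Proposition~\ref{prop:Fiber} as an object of $\Ind\widetilde\CC$. It is a closed $A$--module killed by $\m$. One of its two parity components is non-zero, and we can take a simple quotient of a non-zero finitely generated submodule of this component.

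For $M$, $M'\in\MM$, consider the finite-dimensional algebraic representation of $S$
$$
\EE(M,M')=\Hom_{A_x}(M_x,M'_x)\oplus\Hom_{A_x}(M_x,M'_x\otimes\Pi).
$$
Its space of invariants is $\Hom_A(M,M')$. Since the fibers are semisimple and $S$ is reductive, it follows that $\MM$ is semisimple. By Proposition~\ref{prop:Fiber}, $\EE(M,M')\neq0$ whenever $M$ and $M'$ are non-zero.

For $W\in\Rep S$, consider $W$ as a super vector space with parity given by $z$. Let $M\otimes W$ be the module with fiber $M_x\otimes W$. It is equal to $M\otimes_{E^S}(E\otimes W)^S$, and our choice of parity puts $(E\otimes W)^S$ in $\Ind\ZZ_0$. So $M\otimes W$ belongs to $\MM$, and
\begin{gather*}
\Hom_A(M\otimes W,M')=\Hom_S(W,\EE(M,M')),\\
\EE(M,M'\otimes W)=\EE(M,M')\otimes W.
\end{gather*}

Fix a simple $M\in\MM$, and let $\EE=\EE(M,M)$ be the algebra defined by composition. By Proposition~\ref{prop:Fiber}, $\EE$ is a matrix algebra if $\Omega\not\cong\Omega\otimes\Pi$, and a product of two matrix algebras otherwise.

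The above formulas show that every simple object of $\MM$ is a summand of some $M\otimes W$. They also show that the functor $\EE(M,-)$ is fully faithful on the objects $M\otimes W$, which it sends to the free equivariant modules $\EE\otimes W$. Every finite-dimensional $S$--equivariant right $\EE$--module is a summand of a free one. Hence $\EE(M,-)$ is an equivalence from $\MM$ to the category of these equivariant modules.

Since $\EE^S=\End_A(M)=\C$, the group $S$ permutes the simple factors of $\EE$ transitively. Let $S'_\psi$ be the stabilizer of one factor $\End(\C^a)$. It has index at most $2$. The module $M$ is homogeneous for the degree, and tensor product with an irreducible $W$ shifts this degree by $N$ times the character of $Z(G)$ on $W$. It follows that $Z(G)$ acts trivially on $\EE$, and is contained in $S'_\psi$.

The action of $S'_\psi$ on $\End(\C^a)$ gives a homomorphism $S'_\psi\to\mathrm{PGL}_a(\C)$. Let $\widetilde S_\psi$ be the pull-back of $\GL_a(\C)$. Restricting to our factor identifies the $S$--equivariant $\EE$--modules with the $S'_\psi$--equivariant right $\End(\C^a)$--modules. The latter are the modules $(\C^a)^*\otimes W'$, where $W'$ is a representation of $\widetilde S_\psi$ in which $\C^*$ acts tautologically. This is the bijection of Theorem~\ref{thm:Main}. The finite dimensionality is part of the next lemma. \qed

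\begin{lem}
\label{lem:Empty}
Let the simple module $L$ correspond to $M\in\MM$. For every $T\in\TT$, the space $L(T)$ is the subspace of $\Hom(FT,M)$ formed by the morphisms that factor through a projective object of $\CC$, and it is finite-dimensional. In particular, $\dim L(\emptyset)$ is the multiplicity of $FT_\one$ as a direct summand of the object $M\in\Ind\CC$.
\end{lem}

\begin{proof}
A vector of $L(T)$ defines a morphism of presheaves $FT\to M$. This gives a module map from $L$ to the module $T\mapsto\Hom(FT,M)$. It is an isomorphism on $\JJ$, so it is injective since $L$ is simple. The space $\Hom(FT,M)=\Hom((FT)_E,M_x)^S$ is finite-dimensional.

The simple module $L$ is generated by its values on $\JJ$. Consider a skein between $T$ and an object of $\JJ$. By pulling part of its projective strand next to $T$, we can write it as the composition of a coupon $T\to P$, with $P\in\JJ$, and of a skein between objects of $\JJ$. This gives the description of $L(T)$.

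Finally, a morphism $\one\to M$ factors through a projective exactly when it extends to the injective hull $FT_\one$. A morphism $FT_\one\to M$ is split injective exactly when it is non-zero on the socle.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:SLn}}

Let $\delta$ be the greatest common divisor of the numbers $d_ik_i$. The homomorphism $(g_i)\mapsto\prod_i(\det g_i)^{d_ik_i/\delta}$ identifies the group of components of $S_\psi$ with the $\delta$--roots of unity. It sends a scalar $t\in Z(G)$ to $t^{n/\delta}$, so $Z(G)$ meets every component. Since $S'_\psi$ contains $Z(G)$ and the identity component, it is equal to $S_\psi$.

It remains to split the extension $\widetilde S_\psi$. It has a unique splitting over the simply connected group $\prod_i\SL_{m_i}(\C)$. It is therefore pulled back from the quotient $D=S_\psi/\prod_i\SL_{m_i}(\C)$, which is a diagonalizable group with cyclic group of components. The commutator of the extension $\widetilde D$ is an alternating bicharacter of $D$. It is trivial on the identity component, because the character group of $D$ is discrete. It is then trivial, because the group of components is cyclic. So $\widetilde D$ is diagonalizable. The tautological character of $\C^*$ extends to $\widetilde D$, which splits the extension. \qed

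\subsection{Proof of Theorem~\ref{thm:Algebra}}

The first assertion was proved in \S\ref{subsect:Type}. For $X\in\CC$, let $\chi_X\colon\one\to\LL$ be given by the closed loop colored by $X$. It is additive in exact sequences.

(1) Push the knot $K$ into $\Sigma^\circ\times[0,1]$. It then defines a morphism $\LL\to A$. The class of $V^\Fr$ maps to $\sum_i(-1)^i[\Phi^i(V)]$ in the Grothendieck group of $\CC$. So $K^V$ acts on $L(\emptyset)\subset\Hom(\one,M)$ through the image of $\sum_i(-1)^i\chi_{\Phi^i(V)}$, which lies in $B_0$. The $i$--th term is the supertrace of the holonomy on a space of parity $i$. The signs cancel, and the sum is the function $x\mapsto\Tr_Vx(K)$. It acts on $M$ by its value on the orbit of $x$.

(2) With the notation of \S\ref{subsect:ProofMain},
$$
\Hom(\one,M\otimes W)=\bigl(\Hom(\one,M_x\oplus M_x\otimes\Pi)\otimes W\bigr)^S.
$$
This space is zero for all but finitely many irreducible $W$. Each $M\otimes W$ has finite length, and every simple object of $\MM$ is a summand of one of them. We conclude by Lemma~\ref{lem:Empty}.

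(3) In this case $S=Z(G)$, so $\EE=\EE^S=\C$. The simple objects of $\MM$ are the $M\otimes W$, where $W$ ranges over the characters of $Z(G)$. They have distinct degrees, and $L(\emptyset)\neq0$ requires degree zero.

(4) Fix $\OO$ and a non-zero $Q\in\JJ$. Let $\Lambda$ be the skein algebra of $\Sigma$ for the category $\overline\TT$. Let $s\in\Lambda$ be a non-separating simple closed curve colored by $Q$. Choose a handlebody bounded by $\Sigma$ in which this curve is the core of the first handle. The algebra $\Lambda$ acts on $\Hom(\one,\LL^{\otimes g})$, where $\LL^{\otimes g}$ is the internal skein module of the handlebody. The element $s^k$ sends the empty skein to $\chi_{Q^{\otimes k}}\otimes1\otimes\dots\otimes1$.

The sum of the $X^*\otimes X$ over all simple objects $X$ embeds in $\LL$, as the image of the coradical of $R$. So the $\chi_X$ with $X$ simple are linearly independent. Since $Q^{\otimes k}\neq0$, it follows that $\chi_{Q^{\otimes k}}\neq0$, and $s$ is not nilpotent.

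The algebra $\Lambda$ has countable dimension over $\C$, so its Jacobson radical is nil by Amitsur's theorem. There is therefore an irreducible representation of $\Lambda$ on which $s$ acts non-trivially. It is also an irreducible representation of the skein algebra of $\TT$. The corresponding simple module is killed by $\p_\OO$ but not by $\Id_Q$, so it has type $\OO$. \qed

\end{document}
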